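\documentclass[oneside, 12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\U}{\mathbf{U}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Best constants in Carleson's theorems]
{Best constants in Carleson's embedding and interpolation theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a measure on the unit disk. We prove that the embedding constant of $H^2$ in $L^2(\mu)$ is at most $e$ times its supremum over normalized reproducing kernels, and that $e$ is optimal. This improves the constant $2e$ of Petermichl, Treil and Wick. We also find the best constant in Carleson's interpolation theorem for every value of the separation constant $\delta$: it equals $e^{t+\sinh t}$, where $\cosh t=1+\log\frac1\delta$. The upper estimates rest on a plurisubharmonic minorant in the first problem, and in the second on an induction borrowed from the theory of lattice gases. As consequences we answer a question of Nicolau, Ortega-Cerd\`a and Seip and obtain the sharp Riesz bounds for sequences of reproducing kernels.
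\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $\U$ is the open unit disk, $\T$ is its boundary, $m$ is the normalized arc length on $\T$, and $P[h]$ is the Poisson integral of $h\in L^1(\T)$. The norm of the Hardy space $H^p$ is denoted by $\|\cdot\|_p$. For the theory of these spaces see \cite{GARNETT, KOOSIS}. We write
\begin{equation*}
b_a(z)=\frac{z-a}{1-\bar az},\qquad k_a(z)=\frac{\sqrt{1-|a|^2}}{1-\bar az},\qquad \rho(z,w)=|b_w(z)|.
\end{equation*}
Thus $\|k_a\|_2=1$, $\langle f,k_a\rangle=\sqrt{1-|a|^2}\,f(a)$, and
\begin{equation}\label{EQ.RHO}
1-\rho^2(z,w)=\frac{(1-|z|^2)(1-|w|^2)}{|1-\bar zw|^2}.
\end{equation}

For a positive Borel measure $\mu$ on $\U$, let $C(\mu)$ be the least constant in the inequality
\begin{equation*}
\int_\U|f|^p\,d\mu\le C(\mu)\|f\|_p^p,\qquad f\in H^p.
\end{equation*}
It does not depend on $p\in(0,\infty)$, as one sees by taking powers of the outer factor of $f$. The function
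\begin{equation*}
\tilde\mu(z)=\int_\U|k_z|^2\,d\mu=\int_\U\frac{1-|z|^2}{|1-\bar zw|^2}\,d\mu(w)
\end{equation*}
does not exceed $C(\mu)$. Carleson's embedding theorem \cite{CARLESON.62} gives the converse estimate $C(\mu)\le A\sup\tilde\mu$ with an absolute constant $A$. Explicit values of $A$ can be found in Nikolski's book \cite{NIKOLSKI}. The best value known to us is $A=2e$, due to Petermichl, Treil and Wick \cite{PTW}. The optimal value has remained undetermined.

For a finite or infinite sequence $Z=(z_j)$ in $\U$ put
\begin{equation*}
\delta_j=\prod_{k\ne j}\rho(z_j,z_k),\qquad \delta(Z)=\inf_j\delta_j.
\end{equation*}
The constant of interpolation $M(Z)$ is the least $M$ such that every problem $F(z_j)=w_j$ with $|w_j|\le1$ has a solution with $\|F\|_\infty\le M$. Carleson's interpolation theorem \cite{CARLESON.58} states that $M(Z)<\infty$ if and only if $\delta(Z)>0$. The best constant in this theorem is
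\begin{equation*}
M(\delta)=\sup\{M(Z):\delta(Z)\ge\delta\},\qquad 0<\delta<1.
\end{equation*}
It is known that $M(\delta)$ has the order $\frac1\delta\log\frac1\delta$ as $\delta\to0$; see \cite[Chapter VII]{GARNETT}. Two explicit upper bounds are
\begin{equation}\label{EQ.OLD}
M(\delta)\le\Big(\frac{1+\sqrt{1-\delta^2}}{\delta}\Big)^2,\qquad M(\delta)\le\frac{2e}{\delta}\Big(1+2\log\frac1\delta\Big).
\end{equation}
The first is due to Earl \cite{EARL}. The second comes from Jones's interpolation formula \cite{JONES} in the forms given in \cite{VGH, NOS}.

The two theorems are linked by duality. Let $\mu_{Z,s}$ be the measure with mass $(1-|z_j|^2)\delta_j^{-s}$ at each point $z_j$. Then
\begin{equation}\label{EQ.DUAL}
M(Z)=C(\mu_{Z,1})\qquad\text{for finite }Z,
\end{equation}
see \cite[Chapter VII, \S1]{GARNETT}. For infinite $Z$, a normal families argument shows that $M(Z)$ is the supremum of $M(Z')$ over the finite subsets $Z'\subset Z$.

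Our proof of the embedding inequality resembles the method of plurisubharmonic minorants. Hollenbeck and Verbitsky \cite{HV} used it to find the norm of the Riesz projection, and Melentijevi\'c and Markovi\'c \cite{MM} used it for joint estimates of the analytic and co-analytic projections. In this method one bounds the difference of the two sides of an inequality from below by a plurisubharmonic function of suitable analytic functions, applies the sub-mean-value property, and matches the resulting constant by test functions. Our minorant is
\begin{equation}\label{EQ.PHI}
\Phi(\xi,w)=|\xi|^pe^{-\re w},\qquad(\xi,w)\in\C^2.
\end{equation}

Our first result determines the constant in the embedding theorem.

\begin{theorem}\label{TH.1}
Let $\mu$ be a finite positive Borel measure on $\U$ and let $0<p<\infty$. Then
\begin{equation}\label{EQ.TH1}
\int_\U|f|^pe^{-\tilde\mu}\,d\mu\le\|f\|_p^p,\qquad f\in H^p,
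\end{equation}
and consequently
\begin{equation}\label{EQ.E}
C(\mu)\le e\sup_{z\in\supp\mu}\tilde\mu(z).
\end{equation}
The constant $e$ is the best possible, even if the supremum is taken over $\U$.
\end{theorem}

The second result gives the constant in the interpolation theorem.

\begin{theorem}\label{TH.2}
Let $0<\delta<1$, and define $t>0$ by $\cosh t=1+\log\frac1\delta$. Then
\begin{equation*}
M(\delta)=e^{t+\sinh t}.
\end{equation*}
More generally, for every $s\ge0$ we have
\begin{equation}\label{EQ.TH2}
\sup\{C(\mu_{Z,s}):\delta(Z)\ge\delta\}=\delta^{1-s}e^{t+\sinh t},
\end{equation}
and the supremum over finite sequences is the same.
\end{theorem}

For example, $M(\frac12)=11.99\ldots$, while the bounds \eqref{EQ.OLD} are $13.92\ldots$ and $25.94\ldots$. As $\delta\to0$ we get $M(\delta)=\frac e\delta\big(1+2\log\frac1\delta+o(1)\big)$.

Behind Theorem \ref{TH.2} there is a refinement of the sub-mean-value inequality for $|F|^p$, with one additional term for each zero of $F$.

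\begin{theorem}\label{TH.3}
For $0<p<\infty$ and $F\in H^p$, $F\not\equiv0$, we have
\begin{equation}\label{EQ.TH3}
|F(0)|^p+\frac p{p+2}\sum_{F(z)=0}(1-|z|^2)^{p+1}|F'(z)|^p\le\|F\|_p^p.
\end{equation}
For every $p$ the constant $\frac p{p+2}$ is the best possible.
\end{theorem}

Havin (see his appendix in \cite{KOOSIS}) showed that $M(Z)$ is comparable with
\begin{equation*}
c_H(Z)=\sup_k\sum_j\frac{1-\rho^2(z_j,z_k)}{\delta_j}.
\end{equation*}
Nicolau, Ortega-Cerd\`a and Seip \cite{NOS} placed the least constant $\kappa$ in the inequality $M(Z)\le\kappa\,c_H(Z)$ between $\pi/\log4$ and $2e$, and left its value open.

\begin{corollary}\label{COR.HAVIN}
The least constant is $\kappa=e$.
\end{corollary}

Let us say which ingredients come from earlier work. The telescoping integral in Section 3 goes back to Jones \cite{JONES}; see also \cite{VGH, NOS}. Functions of the form $|f|^2e^{\varphi}$ are the basis of Uchiyama's lemma and of \cite{PTW}. What removes the factor $2$ is that we replace the ordering of points by their distance to $\T$ with an exponentially smoothed ordering. The induction in Section 4 is Dobrushin's argument for repulsive lattice gases \cite{DOBRUSHIN}, in the soft-core form given by Sokal \cite{SOKAL}; see also \cite{SS}. We have not seen it applied to interpolation, and we give it in full. The substitution $\zeta\mapsto\zeta^N$ in Section 2 is the usual way of imitating independent random variables on the circle.

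\section{Lower estimates of the constants}

For $L>0$ let
\begin{equation}\label{EQ.LAMBDA}
\Lambda(L)=\min_{\beta>0}\Big(1+\frac1\beta\Big)e^{\beta L}.
\end{equation}
The minimum is attained at the positive root of $\beta+\beta^2=1/L$. If $L=2\log\frac1\delta=2(\cosh t-1)$, this root is $1/(e^t-1)$, and therefore
\begin{equation}\label{EQ.LT}
\Lambda\Big(2\log\frac1\delta\Big)=\exp(t+1-e^{-t})=\delta\,e^{t+\sinh t}.
\end{equation}
Since $e^x\ge ex$, we also have $\Lambda(L)\ge eL$.

All our lower estimates follow from one construction.

\begin{proposition}\label{PROP.LOWER}
Let $L>0$, $s\ge0$, $\eta>0$ and $0<R<e^{sL/2}\Lambda(L)$. There is a finite set $Z\subset\U$ such that
\begin{equation*}
\delta(Z)\ge e^{-(L+\eta)/2},\qquad \sup_\U\tilde\mu_{Z,0}\le L+6,\qquad C(\mu_{Z,s})>R.
\end{equation*}
\end{proposition}

The set is built in generations. Each generation is a sparse row of points, much closer to $\T$ than the preceding one. The generations not yet placed are represented by the constant density $L$ on a subset of $\T$.

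We fix $L$ and $s$. For $0<\eps<\min\{1,L\}$ put $a=e^{-\eps/2}$ and $\lambda=1-\eps/L$, and let $I\subset\T$ be the arc with center $1$ and $m(I)=\lambda$. A function on $\T$ is called piecewise continuous if it is bounded and has finitely many discontinuities. The first lemma provides the test function for a single point.

\begin{lemma}\label{LE.MODEL}
Let $0<R_1<e^{sL/2}\Lambda(L)$. For every sufficiently small $\eps$ there is a real piecewise continuous function $\psi$ on $\T$ such that
\begin{equation*}
\int_\T\psi\,dm=0,\qquad\int_Ie^\psi\,dm>1,\qquad \Gamma>R_1\Big(\int_\T e^\psi\,dm-1\Big),
\end{equation*}
where $\Gamma=\eps\exp\big(P[\psi](a)+\frac{sL}2P[\one_I](a)\big)$.
\end{lemma}

\begin{proof}
Let $\beta_0$ be the minimizer in \eqref{EQ.LAMBDA}. Fix $\beta>\beta_0$, so that $\gamma=\beta+\beta^2-1/L>0$, and put
\begin{equation*}
g(z)=1+\frac{\beta\eps z}{1-az},\qquad\psi=\log|g|^2+\beta L(\one_I-\lambda).
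\end{equation*}
For small $\eps$ the function $g$ has no zeros in $\overline\U$. As $g(0)=1$, the mean of $\psi$ is zero. When $\eps\to0$ we have
\begin{equation*}
\|g\|_2^2=1+\frac{\beta^2\eps^2}{1-a^2}=1+\beta^2\eps+O(\eps^2),\qquad g(a)\to1+\beta,\qquad P[\one_I](a)\to1.
\end{equation*}
Hence $\Gamma/\eps\to(1+\beta)^2e^{sL/2}$.

The arc $\T\setminus I$ has center $-1$ and measure $\eps/L$, and $|g|^2=1+O(\eps)$ on it. Moreover, $e^\psi=e^{\beta\eps}|g|^2$ on $I$ and $e^\psi=e^{\beta\eps-\beta L}|g|^2$ on $\T\setminus I$. It follows that
\begin{equation*}
\int_Ie^\psi\,dm=1+\gamma\eps+O(\eps^2),\qquad\int_{\T\setminus I}e^\psi\,dm=\frac{e^{-\beta L}}L\,\eps+O(\eps^2).
\end{equation*}
So the first of these integrals exceeds $1$ for small $\eps$, and
\begin{equation*}
\lim_{\eps\to0}\frac{\Gamma}{\int_\T e^\psi\,dm-1}=\frac{(1+\beta)^2e^{sL/2}}{\gamma+e^{-\beta L}/L}.
\end{equation*}
As $\beta$ decreases to $\beta_0$, the right side tends to $L(1+\beta_0)^2e^{\beta_0L}e^{sL/2}=e^{sL/2}\Lambda(L)$. It remains to take $\beta$ close to $\beta_0$.
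\end{proof}

Fix such $\eps$ and $\psi$. We consider triples $(Z,E,h)$, where $Z\subset\U$ is finite, $E\subset\T$ is a finite union of arcs, and $h$ is real and piecewise continuous on $\T$. With a triple we associate the functions
\begin{align*}
V(z)&=\sum_{w\in Z\setminus\{z\}}\log\frac1{\rho^2(z,w)}+LP[\one_E](z),\\
K(z)&=\sum_{w\in Z}\big(1-\rho^2(z,w)\big)+LP[\one_E](z),
\end{align*}
and the numbers
\begin{equation*}
A=\int_Ee^h\,dm,\qquad H=\int_\T e^h\,dm,\qquad S=\sum_{z\in Z}(1-|z|^2)\,e^{P[h](z)+\frac s2V(z)}.
\end{equation*}
The triple is \emph{admissible} if $V<L+\eps$ on $Z$ and $K<L+6$ on $\U$.

For a positive integer $N$ put $r=a^{1/N}$ and $Y_N=\{r\omega:\omega^N=1,\ \omega\in E\}$. We define a new triple by
\begin{equation*}
Z_N=Z\cup Y_N,\qquad E_N=\{\zeta\in E:\zeta^N\in I\},\qquad h_N(\zeta)=h(\zeta)+\one_E(\zeta)\psi(\zeta^N).
\end{equation*}
The quantities associated with it carry the index $N$.

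\begin{lemma}\label{LE.STEP}
If $(Z,E,h)$ is admissible, then so is $(Z_N,E_N,h_N)$ for all large $N$. As $N\to\infty$, we have $V_N\to V$ on $Z$, $m(E_N)\to\lambda m(E)$, and
\begin{equation*}
A_N\to A\int_Ie^\psi\,dm,\qquad H_N\to H+A\Big(\int_\T e^\psi\,dm-1\Big),\qquad\liminf S_N\ge S+A\Gamma.
\end{equation*}
\end{lemma}

\begin{proof}
By Fej\'er's lemma, $\int\phi(\zeta)\chi(\zeta^N)\,dm\to\int\phi\,dm\int\chi\,dm$ for $\phi\in L^1(\T)$ and $\chi\in L^\infty(\T)$. This gives the limits of $m(E_N)$, $A_N$ and $H_N$. It also shows that $P[h_N]\to P[h]$ and $P[\one_{E_N}]\to\lambda P[\one_E]$ locally uniformly in $\U$.

We have $N(1-r^2)\le\eps$ and $N(1-r^2)\to\eps$. By \eqref{EQ.RHO} and the convergence of Riemann sums, both
\begin{equation*}
\sum_{w\in Y_N}\big(1-\rho^2(z,w)\big)\qquad\text{and}\qquad\sum_{w\in Y_N}\log\frac1{\rho^2(z,w)}
\end{equation*}
tend to $\eps P[\one_E](z)$ locally uniformly. Since $\eps+\lambda L=L$, we conclude that $V_N\to V$ on $Z$ and that $K_N\to K$ locally uniformly in $\U$.

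We now estimate $V_N$ at a new point $w\in Y_N$. The contribution of $Z$ tends to zero uniformly in $w$, because $|w|=r\to1$. The term $LP[\one_{E_N}]$ is at most $L$. The points of $Y_N$ are zeros of the Blaschke product $b_a(z^N)$. Differentiating it at $w$, we obtain
\begin{equation*}
\prod_{w'\in Y_N\setminus\{w\}}\rho(w,w')\ge\frac{(1-r^2)Nr^{N-1}}{1-a^2}\longrightarrow\frac{\eps/2}{\sinh(\eps/2)}>e^{-\eps/2}.
\end{equation*}
Hence $V_N<L+\eps$ on $Z_N$ for large $N$.

To estimate $K_N$, we use the identity
\begin{equation*}
\frac1N\sum_{\omega^N=1}\frac{1-|u|^2}{|1-u\omega|^2}=\frac{1-|u|^{2N}}{|1-u^N|^2}
\end{equation*}
with $u=r\bar z$. Since $|u^N|\le a$ and $1-|z|^2\le1-|u|^2$, it gives
\begin{equation*}
\sum_{w\in Y_N}\big(1-\rho^2(z,w)\big)\le N(1-r^2)\frac{1+a}{1-a}\le\eps\coth\frac\eps4\le4+\eps\le5
\end{equation*}
for all $z\in\U$. Choose $r_0<1$ such that $\sum_{w\in Z}(1-\rho^2(z,w))<1$ for $|z|>r_0$. Then $K_N<L+6$ for $|z|>r_0$. On the compact disk $|z|\le r_0$ the same inequality holds for large $N$, by uniform convergence. Thus the new triple is admissible.

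Finally, the terms of $S_N$ with $z\in Z$ converge to the terms of $S$. Let $E'$ be a finite union of closed arcs, contained in the interior of $E$ and free of discontinuities of $h$. Uniformly for $\omega\in E'$ we have $P[h](r\omega)\to h(\omega)$ and $P[\one_{\T\setminus E}](r\omega)\to0$. Also, the Poisson integral of $\chi(\zeta^N)$ is $P[\chi](z^N)$. Therefore, uniformly for $\omega\in E'$ with $\omega^N=1$,
\begin{equation*}
P[h_N](r\omega)=h(\omega)+P[\psi](a)+o(1),\qquad P[\one_{E_N}](r\omega)=P[\one_I](a)+o(1).
\end{equation*}
Since $V_N\ge LP[\one_{E_N}]$, these points contribute at least $\Gamma\int_{E'}e^h\,dm+o(1)$ to $S_N$. Letting $E'$ exhaust $E$ up to a null set, we finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP.LOWER}]
Choose $R_1$ with $R<R_1<e^{sL/2}\Lambda(L)$. Take $\eps<\eta$ and $\psi$ from Lemma \ref{LE.MODEL}, and fix $q$ with $1<q<\int_Ie^\psi\,dm$. The triple $(\emptyset,\T,0)$ is admissible and has $A=H=1$ and $S=0$. Applying Lemma \ref{LE.STEP} $n$ times, with a sufficiently large $N$ at each step, we obtain an admissible triple with
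\begin{equation*}
H\ge A\ge q^n,\qquad S\ge R_1(H-1).
\end{equation*}
The last inequality is preserved at each step because $\Gamma>R_1(\int_\T e^\psi\,dm-1)$.

For large $n$ we thus have an admissible triple $(Z^0,E^0,h^0)$ with $S^0>RH^0$. Choose $\theta>0$ such that $e^{-s\theta}S^0>RH^0$. Let $f$ be the outer function with $|f|^2=e^{h^0}$ on $\T$. Then $\|f\|_2^2=H^0$ and $|f|^2=e^{P[h^0]}$ in $\U$.

It remains to get rid of the boundary density. We continue to apply Lemma \ref{LE.STEP}, choosing the numbers $N$ so large that the values of $V$ on $Z^0$ change by less than $\theta$ in total and $m(E)$ tends to zero. After finitely many steps we reach an admissible triple $(Z,E,h)$ with $Z\supset Z^0$ and $LP[\one_E]<\theta$ on $Z^0$.

For this set $Z$ we have $\tilde\mu_{Z,0}\le K<L+6$, and $\delta_j^{-2}\le e^{V(z_j)}<e^{L+\eta}$ for all $j$. For $z_j\in Z^0$ we also have $\delta_j^{-2}\ge e^{V^0(z_j)-2\theta}$. Consequently
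\begin{equation*}
\int_\U|f|^2\,d\mu_{Z,s}\ge e^{-s\theta}S^0>R\|f\|_2^2.\qedhere
\end{equation*}
\end{proof}

\section{A plurisubharmonic minorant and the proof of Theorem \ref{TH.1}}

Assume for the moment that $\mu$ has compact support in $\U$. Write
\begin{equation*}
d(z)=1-|z|^2,\qquad P(z,\zeta)=\frac{d(z)}{|1-\bar z\zeta|^2},\qquad\pi_z(\tau)=\frac{e^{-\tau/d(z)}}{d(z)}.
\end{equation*}
Each $\pi_z$ is a probability density on $(0,\infty)$. For $\tau\ge0$ define
\begin{equation*}
W_\tau(z)=\int_\U\big(1-e^{-\tau/d(w)}\big)\frac{1+\bar wz}{1-\bar wz}\,d\mu(w).
\end{equation*}
This function is analytic on $\overline\U$ and has nonnegative real part there. The next lemma contains the pointwise inequalities we need; $\Phi$ is the function \eqref{EQ.PHI}.

\begin{lemma}\label{LE.POINT}
For $\xi\in\C$ and $\zeta\in\T$ we have
\begin{equation}\label{EQ.MINOR}
|\xi|^p\ge\int_\U\int_0^\infty\Phi\big(\xi,W_\tau(\zeta)\big)P(z,\zeta)\pi_z(\tau)\,d\tau\,d\mu(z).
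\end{equation}
For $z\in\U$ we have
\begin{equation}\label{EQ.AVER}
\int_0^\infty\re W_\tau(z)\,\pi_z(\tau)\,d\tau\le\tilde\mu(z).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\zeta\in\T$ and put $u(\tau)=\re W_\tau(\zeta)$. Then $u(0)=0$ and
\begin{equation*}
u'(\tau)=\int_\U P(z,\zeta)\pi_z(\tau)\,d\mu(z)\ge0.
\end{equation*}
The right side of \eqref{EQ.MINOR} therefore equals $|\xi|^p\int_0^\infty e^{-u}u'\,d\tau$, which is at most $|\xi|^p$.

For the second inequality note that
\begin{equation*}
\int_0^\infty\big(1-e^{-\tau/d(w)}\big)\pi_z(\tau)\,d\tau=\frac{d(z)}{d(z)+d(w)}
\end{equation*}
and
\begin{equation*}
\re\frac{1+\bar wz}{1-\bar wz}=\frac{d(z)+d(w)-d(z)d(w)}{|1-\bar wz|^2}\le\frac{d(z)+d(w)}{|1-\bar wz|^2}.
\end{equation*}
Multiplying these relations and integrating with respect to $d\mu(w)$, we get \eqref{EQ.AVER}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH.1}]
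Let $\mu$ have compact support and let $f\in H^p$. The function $\Phi(f,W_\tau)=|fe^{-W_\tau/p}|^p$ is subharmonic, and $fe^{-W_\tau/p}\in H^p$. Hence
\begin{equation*}
\int_\T\Phi\big(f(\zeta),W_\tau(\zeta)\big)P(z,\zeta)\,dm(\zeta)\ge\Phi\big(f(z),W_\tau(z)\big),\qquad z\in\U.
\end{equation*}
We put $\xi=f(\zeta)$ in \eqref{EQ.MINOR} and integrate over $\T$. Using Jensen's inequality and \eqref{EQ.AVER}, we obtain
\begin{equation*}
\|f\|_p^p\ge\int_\U|f(z)|^p\int_0^\infty e^{-\re W_\tau(z)}\pi_z(\tau)\,d\tau\,d\mu(z)\ge\int_\U|f|^pe^{-\tilde\mu}\,d\mu.
\end{equation*}
For general $\mu$ we apply this to the restriction $\mu_r$ of $\mu$ to the disk $|z|\le r$. Since $\tilde\mu_r\le\tilde\mu$, monotone convergence gives \eqref{EQ.TH1}.

If $c=\sup_{\supp\mu}\tilde\mu$ is finite and positive, then \eqref{EQ.TH1} for the measure $\mu/c$ yields \eqref{EQ.E}.

Finally, suppose that $C(\mu)\le A\sup_\U\tilde\mu$ for all $\mu$. Proposition \ref{PROP.LOWER} with $s=0$ gives $A(L+6)\ge\Lambda(L)\ge eL$ for every $L>0$. Thus $A\ge e$.
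\end{proof}

\section{Proofs of Theorems \ref{TH.2} and \ref{TH.3}}

Let $Z=\{z_1,\dots,z_n\}$ be a finite set and let $B=\prod_jb_{z_j}$. Since
\begin{equation*}
\tilde\mu_{Z,0}(z_j)\le1+2\log\frac1{\delta_j},
\end{equation*}
Theorem \ref{TH.1} already gives $M(\delta)\le\frac e\delta(1+2\log\frac1\delta)$. To obtain the exact value we have to treat the interaction of each point with itself without loss. We therefore prove a stronger inequality, with a remainder term. This term coincides with \eqref{EQ.PHI} for $p=2$ and $w=-2\beta\log B$, that is, with $|f|^2|B|^{2\beta}$. In this form the inequality can be proved by induction on $n$.

\subsection{Two determinant identities}
For $x=(x_1,\dots,x_n)\in[0,\infty)^n$ define a finite rank operator on $H^2$ and its quadratic form by
\begin{equation*}
T_xf=\sum_jx_j\langle f,k_{z_j}\rangle k_{z_j},\qquad Q_x(f)=\|f\|_2^2-\sum_jx_j(1-|z_j|^2)|f(z_j)|^2.
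\end{equation*}
Thus $Q_x(f)=\langle(I-T_x)f,f\rangle$, where $I$ now denotes the identity. Put $D(x)=\det(I-T_x)$. We call $x$ \emph{regular} if $I-T_x$ is positive and invertible. In that case $D(x)>0$, and we set
\begin{equation*}
\Pi_x(a)=\langle(I-T_x)^{-1}k_a,k_a\rangle,\qquad a\in\U.
\end{equation*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{EQ.CS}
(1-|a|^2)|f(a)|^2\le\Pi_x(a)Q_x(f),\qquad f\in H^2.
\end{equation}
We write $x^{(j)}$ for the vector obtained from $x$ by replacing $x_j$ with $0$.

\begin{lemma}\label{LE.DET}
If $x^{(j)}$ is regular, then
\begin{equation}\label{EQ.DET1}
D(x)=D(x^{(j)})\big(1-x_j\Pi_{x^{(j)}}(z_j)\big).
\end{equation}
If $x$ is regular and $a\in\U$, then
\begin{equation}\label{EQ.DET2}
\Pi_x(a)=\frac{D(x^a)}{D(x)},\qquad\text{where }x^a=\big(x_j\rho^2(a,z_j)\big)_{j=1}^n.
\end{equation}
\end{lemma}

\begin{proof}
The first identity is the formula for the determinant of a rank one perturbation.

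For the second, we use Cramer's rule in a finite-dimensional subspace containing $k_a$ and all $k_{z_j}$. It shows that $\Pi_x(a)D(x)$ is the determinant of the compression of $I-T_x$ to the orthogonal complement of $k_a$. This complement is $b_aH^2$. Multiplication by $b_a$ is a unitary map of $H^2$ onto it, and $Q_x(b_af)=Q_{x^a}(f)$. Hence the compression is unitarily equivalent to $I-T_{x^a}$.
\end{proof}

\subsection{The main inequality}

\begin{lemma}\label{LE.MAIN}
Let $\beta>0$, and suppose that
\begin{equation}\label{EQ.COND}
0\le x_j\le\frac\beta{1+\beta}\,\delta_j^{2\beta},\qquad j=1,\dots,n.
\end{equation}
Then $x$ is regular, and
\begin{equation}\label{EQ.IND}
\Pi_x(a)|B(a)|^{2\beta}\le1,\qquad a\in\U.
\end{equation}
\end{lemma}

\begin{proof}
For $n=0$ we have $\Pi_x=B=1$. Let $n\ge1$, and assume the lemma for sets of $n-1$ points.

Let $x$ be any vector satisfying \eqref{EQ.COND}, and fix $j$. Removing $z_j$ from $Z$ only increases the numbers $\delta_k$, $k\ne j$. So the induction hypothesis applies to $Z\setminus\{z_j\}$. It shows that $x^{(j)}$ is regular and, with $a=z_j$, that $\Pi_{x^{(j)}}(z_j)\le\delta_j^{-2\beta}$. Therefore
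\begin{equation*}
\sigma:=x_j\Pi_{x^{(j)}}(z_j)\le\frac\beta{1+\beta}.
\end{equation*}
By \eqref{EQ.CS} we have $Q_x\ge(1-\sigma)Q_{x^{(j)}}$, so $x$ is regular.

Let $0<\theta\le1$, and let $y$ be obtained from $x$ by replacing $x_j$ with $\theta x_j$. Applying \eqref{EQ.DET1} to $x$ and to $y$, we find
\begin{equation}\label{EQ.RATIO}
\frac{D(y)}{D(x)}=\frac{1-\theta\sigma}{1-\sigma}=1+(1-\theta)\frac\sigma{1-\sigma}\le1+\beta(1-\theta)\le\theta^{-\beta}.
\end{equation}
The last step holds because $\theta^{-\beta}$ is a convex function of $\theta$.

Inequality \eqref{EQ.IND} is trivial for $a\in Z$. For $a\notin Z$ we pass from $x$ to $x^a$ in $n$ steps, multiplying the $j$-th coordinate by $\rho^2(a,z_j)$ at the $j$-th step. Every intermediate vector satisfies \eqref{EQ.COND}, so \eqref{EQ.RATIO} applies at each step. By \eqref{EQ.DET2},
\begin{equation*}
\Pi_x(a)=\frac{D(x^a)}{D(x)}\le\prod_j\rho^{-2\beta}(a,z_j)=|B(a)|^{-2\beta}.\qedhere
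\end{equation*}
\end{proof}

Take equality in the upper bounds \eqref{EQ.COND}, and combine \eqref{EQ.IND} with \eqref{EQ.CS} at $a=0$. For every $f\in H^2$ and $\beta>0$ we obtain
\begin{equation}\label{EQ.KEY}
\|f\|_2^2-\frac\beta{1+\beta}\sum_j(1-|z_j|^2)\,\delta_j^{2\beta}|f(z_j)|^2\ge|f(0)|^2|B(0)|^{2\beta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{TH.2}]
Let $\delta(Z)\ge\delta$. Every finite subset $Z'$ of $Z$ also satisfies $\delta(Z')\ge\delta$. Applying \eqref{EQ.KEY} to these subsets, we get
\begin{equation*}
C(\mu_{Z,0})\le\Big(1+\frac1\beta\Big)\delta^{-2\beta}\qquad\text{for all }\beta>0.
\end{equation*}
Since $\mu_{Z,s}\le\delta^{-s}\mu_{Z,0}$, it follows that $C(\mu_{Z,s})\le\delta^{-s}\Lambda(2\log\frac1\delta)$.

For the opposite estimate, apply Proposition \ref{PROP.LOWER} with $L=2\log\frac1\delta-\eta$. It shows that the supremum of $C(\mu_{Z,s})$ over finite sets with $\delta(Z)\ge\delta$ is at least $e^{sL/2}\Lambda(L)$. Letting $\eta\to0$ and using \eqref{EQ.LT}, we obtain \eqref{EQ.TH2}.

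The formula for $M(\delta)$ is the case $s=1$, by \eqref{EQ.DUAL} and the sentence following it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH.3}]
Multiple zeros contribute nothing to the sum in \eqref{EQ.TH3}. Let $Z$ be a finite set of simple zeros of $F$, and write $F=BG$. Then
\begin{equation*}
(1-|z_j|^2)|F'(z_j)|=\delta_j|G(z_j)|.
\end{equation*}
Let $f$ be the power $p/2$ of the outer factor of $F$. Then $|G|^p\le|f|^2$ in $\U$ and $\|f\|_2^2=\|F\|_p^p$. Now \eqref{EQ.KEY} with $\beta=p/2$ gives \eqref{EQ.TH3} with the sum restricted to $Z$. We let $Z$ exhaust the simple zeros.

Suppose that \eqref{EQ.TH3} holds with a constant $c$ in place of $\frac p{p+2}$. Let $Z$ be finite with $\delta(Z)\ge\delta$. Taking $F=Bf^{2/p}$ with outer functions $f\in H^2$, we obtain $c\,\delta^pC(\mu_{Z,0})\le1$. Choose $\delta$ so that the minimum in \eqref{EQ.LAMBDA} for $L=2\log\frac1\delta$ is attained at $\beta=p/2$. By Theorem \ref{TH.2} and \eqref{EQ.LT}, the supremum of $C(\mu_{Z,0})$ is then $(1+\frac2p)\delta^{-p}$. Hence $c\le\frac p{p+2}$.
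\end{proof}

\begin{remark}
The connection with lattice gases, which we did not need in the proof, comes from Cauchy's determinant formula. It gives
\begin{equation*}
D(x)=\sum_{J\subset\{1,\dots,n\}}\ \prod_{j\in J}(-x_j)\prod_{\substack{j,k\in J\\ j<k}}\rho^2(z_j,z_k).
\end{equation*}
This is the partition function of a repulsive gas with fugacities $-x_j$. In this language Lemma \ref{LE.MAIN} is a case of the zero-free criterion of Dobrushin and Sokal \cite{DOBRUSHIN, SOKAL}. The number $e$ in \eqref{EQ.E} corresponds to the classical lower bound for the radius of convergence of the Mayer series \cite[Chapter 4]{RUELLE}. Proposition \ref{PROP.LOWER} shows that these general bounds cannot be improved for the particular interaction $\rho^2$.
\end{remark}

\section{Consequences for interpolating sequences}

\subsection{Havin's inequality}

\begin{proof}[Proof of Corollary \ref{COR.HAVIN}]
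By \eqref{EQ.RHO} we have $c_H(Z)=\sup_k\tilde\mu_{Z,1}(z_k)$. For finite $Z$, relations \eqref{EQ.DUAL} and \eqref{EQ.E} give $M(Z)\le e\,c_H(Z)$. The infinite case follows, since $c_H(Z')\le c_H(Z)$ for $Z'\subset Z$.

Conversely, let $\delta(Z)\ge\delta$ and $L=2\log\frac1\delta$. Since $1-\rho^2\le\log\rho^{-2}$, we have $c_H(Z)\le(1+L)/\delta$. On the other hand, $M(\delta)=\Lambda(L)/\delta\ge eL/\delta$. Hence $\kappa\ge eL/(1+L)$ for every $L>0$.
\end{proof}

\subsection{Riesz bounds for reproducing kernels}
Shapiro and Shields \cite{SHSH} proved that the kernels $k_{z_j}$ form a Riesz sequence in $H^2$ when $\delta(Z)>0$. The best bounds in their theorem are also expressed through $M(\delta)$.

\begin{theorem}\label{TH.RIESZ}
If $\delta(Z)\ge\delta$, then for every finitely supported sequence $(c_j)$ we have
\begin{equation*}
\frac\delta{M(\delta)}\sum_j|c_j|^2\le\Big\|\sum_jc_jk_{z_j}\Big\|_2^2\le\delta M(\delta)\sum_j|c_j|^2.
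\end{equation*}
Both constants are the best possible for every $0<\delta<1$.
\end{theorem}

\begin{proof}
We may assume that $Z$ is finite. Let $G$ be the Gram matrix of the kernels $k_{z_j}$. The best constants for $Z$ are $\|G^{-1}\|^{-1}$ and $\|G\|$, and $\|G\|=C(\mu_{Z,0})$.

Put $B_j=B/b_{z_j}$ and $g_j=B_jk_{z_j}/B_j(z_j)$. On $\T$ we have
\begin{equation*}
g_j(\zeta)=B(\zeta)\,\overline{\zeta k_{z_j}(\zeta)}\big/B_j(z_j).
\end{equation*}
So the functions $g_j$ are orthogonal to $BH^2$, which means that they lie in the span of the kernels. They are biorthogonal to the kernels, and hence their Gram matrix is $G^{-1}$. The same boundary formula gives
\begin{equation*}
\Big\|\sum_jc_jg_j\Big\|_2=\Big\|\sum_j\overline{c_j/B_j(z_j)}\,k_{z_j}\Big\|_2.
\end{equation*}
As $|B_j(z_j)|=\delta_j$, this shows that $\|G^{-1}\|=C(\mu_{Z,2})$. Now we apply \eqref{EQ.TH2} with $s=0$ and $s=2$.
\end{proof}

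\section{On vector-valued inequalities}

Let $X$ be a nonzero complex Banach space. For an analytic function $f:\U\to X$ put
\begin{equation*}
\|f\|_p^p=\sup_{r<1}\int_\T\|f(r\zeta)\|_X^p\,dm(\zeta).
\end{equation*}

\begin{corollary}
The embedding constant of a measure $\mu$ for $X$-valued analytic functions equals $C(\mu)$. The constant of interpolation of a sequence $Z$ for $X$-valued data equals $M(Z)$. In particular, the best constants $e$ and $e^{t+\sinh t}$ do not depend on $X$.
\end{corollary}

\begin{proof}
The scalar constants are lower bounds, because $X$ contains a one-dimensional subspace which is the range of a projection of norm one.

Let $r<1$ and $\eta>0$, and let $O$ be the outer function with $|O(\zeta)|=\|f(r\zeta)\|_X+\eta$ on $\T$. Since $\log\|f\|_X$ is subharmonic, we have $\|f(rz)\|_X\le|O(z)|$ in $\U$. Hence
\begin{equation*}
\int_\U\|f(rz)\|_X^p\,d\mu(z)\le C(\mu)\|O\|_p^p.
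\end{equation*}
We let $\eta\to0$ and then $r\to1$, using Fatou's lemma.

If $M(Z)<\infty$, a theorem of P.~Beurling \cite[Chapter VII, Theorem 2.1]{GARNETT} provides functions $F_j\in H^\infty$ with $F_j(z_j)=1$, $F_j(z_k)=0$ for $k\ne j$, and $\sum_j|F_j|\le M(Z)$ in $\U$. For $w_j\in X$ with $\|w_j\|_X\le1$, the function $\sum_jF_jw_j$ solves the interpolation problem and is bounded by $M(Z)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CARLESON.58}
L. Carleson, \textit{An interpolation problem for bounded analytic functions}, Amer. J. Math. \textbf{80} (1958), 921--930.

\bibitem{CARLESON.62}
L. Carleson, \textit{Interpolations by bounded analytic functions and the corona problem}, Ann. of Math. \textbf{76} (1962), 547--559.

\bibitem{DOBRUSHIN}
R.L. Dobrushin, \textit{Estimates of semi-invariants for the Ising model at low temperatures}, Amer. Math. Soc. Transl. Ser. 2 \textbf{177} (1996), 59--81.

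\bibitem{EARL}
J.P. Earl, \textit{On the interpolation of bounded sequences by bounded functions}, J. London Math. Soc. (2) \textbf{2} (1970), 544--548.

\bibitem{GARNETT}
J.B. Garnett, \textit{Bounded Analytic Functions}, Springer, New York, 2007.

\bibitem{HV}
B. Hollenbeck and I.E. Verbitsky, \textit{Best constants for the Riesz projection}, J. Funct. Anal. \textbf{175} (2000), 370--392.

\bibitem{JONES}
P.W. Jones, \textit{$L^\infty$ estimates for the $\bar\partial$ problem in a half-plane}, Acta Math. \textbf{150} (1983), 137--152.

\bibitem{KOOSIS}
P. Koosis, \textit{Introduction to $H_p$ Spaces}, second edition, with two appendices by V.P. Havin, Cambridge University Press, Cambridge, 1998.

\bibitem{MM}
P. Melentijevi\'c and M. Markovi\'c, \textit{Best constants in inequalities involving analytic and co-analytic projections and Riesz's theorem in various function spaces}, arXiv:1912.08944.

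\bibitem{NOS}
A. Nicolau, J. Ortega-Cerd\`a and K. Seip, \textit{The constant of interpolation}, Pacific J. Math. \textbf{213} (2004), 389--398.

\bibitem{NIKOLSKI}
N.K. Nikolski, \textit{Operators, Functions, and Systems: An Easy Reading}, Vols. 1 and 2, Amer. Math. Soc., Providence, 2002.

\bibitem{PTW}
S. Petermichl, S. Treil and B.D. Wick, \textit{Carleson potentials and the reproducing kernel thesis for embedding theorems}, Illinois J. Math. \textbf{51} (2007), 1249--1263.

\bibitem{RUELLE}
D. Ruelle, \textit{Statistical Mechanics: Rigorous Results}, Benjamin, New York, 1969.

\bibitem{SS}
A.D. Scott and A.D. Sokal, \textit{The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma}, J. Stat. Phys. \textbf{118} (2005), 1151--1261.

\bibitem{SHSH}
H.S. Shapiro and A.L. Shields, \textit{On some interpolation problems for analytic functions}, Amer. J. Math. \textbf{83} (1961), 513--532.

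\bibitem{SOKAL}
A.D. Sokal, \textit{Bounds on the complex zeros of (di)chromatic polynomials and Potts-model partition functions}, Combin. Probab. Comput. \textbf{10} (2001), 21--77.

\bibitem{VGH}
S.A. Vinogradov, E.A. Gorin and S.V. Khrushch\"ev, \textit{Free interpolation in $H^\infty$ by the method of P. Jones}, Zap. Nauchn. Sem. LOMI \textbf{113} (1981), 212--214.

\end{thebibliography}

\end{document}
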